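# Contractible symplectic fillings of the Brieskorn sphere Σ(2,3,13)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cavallo proved that the Akbulut–Kirby Mazur manifold bounded by Σ(2,3,13) is not a symplectic filling, even after connected sum with a closed 4-manifold. We place this manifold in an infinite family of homeomorphic, pairwise non-diffeomorphic contractible manifolds. The same conclusion holds for all but two members of the family, and those two are Liouville domains. This disproves the conjecture that no Brieskorn sphere has a rational homology ball symplectic filling.

## 1. Introduction

Brieskorn spheres are oriented as singularity links, and $Y=\Sigma(2,3,13)$. A *symplectic filling* means a weak filling of some contact structure. A *Liouville domain* is a compact exact symplectic manifold whose Liouville field points outward along the boundary. In particular, it is a symplectic filling.

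### Previous results

Gompf [Go] conjectured that no nontrivial Brieskorn sphere bounds a pseudoconvex domain in $\mathbb C^2$. The *generalized Gompf conjecture*, as stated in [Ca], says that no Brieskorn sphere has a rational homology ball symplectic filling. The best previous results all support it.

* Mark and Tosun [MT] showed that the Mazur manifold $W^-(2)$ of Akbulut and Kirby [AK], with boundary $Y$, is not Stein.
* Etnyre, Ozbagci and Tosun [EOT] proved the generalized conjecture for $\Sigma(p,q,pqk+1)$ with $(p,q)\ne(2,3)$. They asked whether any small Seifert space that is not an L-space has a rational homology ball symplectic filling.
* Alfieri, Cavallo and Matkovič [ACM] proved it for $-\Sigma(p,q,r)$. They also proved it for all Milnor fillable contact structures, except possibly on $\Sigma(3,4,5)$, $\Sigma(2,5,7)$ and $\Sigma(2,3,6k+1)$.
* Cavallo [Ca, Theorem 1.1] proved that $W^-(m)\# Z$ is not a symplectic filling for $m=2,3,4$ and any closed $Z$. The boundaries are $Y$, $\Sigma(2,5,7)$ and $\Sigma(3,4,5)$. He left open whether other rational homology balls can fill them.

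### New results

**Theorem A.** There are compact contractible smooth 4-manifolds $W_n$, $n\in\mathbb Z$, with oriented boundary $Y$ and with $W_0=W^-(2)$, such that:

1. The $W_n$ are all homeomorphic, and no two are diffeomorphic.
2. If $n\neq\pm1$, then $W_n\# Z$ is not a symplectic filling for any closed oriented 4-manifold $Z$.
3. $W_1$ and $W_{-1}$ are Liouville domains.

**Theorem B.** For every $p\ge1$, the manifold $Y$ bounds a Liouville domain that is a rational homology ball with fundamental group $\mathbb Z/p$.

**Theorem C.** $\Sigma(2,3,7)$ bounds a Liouville domain that is a rational homology ball.

The case $n=0$ of Theorem A(2) is Cavallo's theorem for $m=2$, which we quote. Part (2) extends it to infinitely many smooth structures on the same topological manifold. Part (3) shows that it cannot be extended to all of them. Thus the generalized Gompf conjecture fails even for contractible fillings, and the question in [EOT] has a positive answer.

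We do not decide whether $W_{\pm1}$ are Stein, so we do not settle Gompf's original conjecture. We prove nothing new about $\Sigma(2,5,7)$ or $\Sigma(3,4,5)$.

### Method

Mark and Tosun [MT, Lemma 3.1] observed that an acyclic Stein filling of $Y$, capped by a certain plumbing $P$, would give an exotic rational elliptic surface. We go in the opposite direction and embed $P$ in a knot surgery on $E(1)$. The main step is an embedded $(-3)$-sphere made from a clasp disc and two vanishing discs. This is related to the double node trick of Fintushel and Stern [FS3], which produces an immersed sphere. Our symplectic forms use the Thurston–Gompf method [GS, §10.2].

All circles are $\mathbb R/\mathbb Z$.

## 2. A sphere from a clasp

### 2.1. The elliptic piece

Let $\pi:E(1)\to\mathbb{CP}^1$ be the rational elliptic surface
$$w^2=z^3-3z+s,$$
with base coordinate $s$. It has nodal fibres over $s=\pm2$ and a fibre $F_\infty$ of type $\widetilde E_8$ over $\infty$. The zero section $\sigma$ has square $-1$.

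For real $s\in(-2,2)$ the cubic has three real roots. The points with $z$ between the two larger roots form a circle, which shrinks to the node as $s\to2$. The two smaller roots give a circle that shrinks as $s\to-2$. In each fibre these circles are the non-identity components of the fixed sets of the involutions
$$(z,w,s)\mapsto(\bar z,\mp\bar w,\bar s).\tag{1}$$
We can therefore trivialize the fibres over $|s|<2$ as groups $T^2=\{(\phi_1,\phi_2)\}$ so that the two circles are $\{\phi_2=\frac12\}$ and $\{\phi_1=\frac12\}$.

Let $X$ be the preimage of the disc $\{|s|\ge1\}\cup\{\infty\}$. It contains three disjoint properly embedded discs:

* the vanishing disc $D_a$, swept out by the first circle over $[1,2]$;
* the vanishing disc $D_b$, swept out by the second circle over $[-2,-1]$;
* the disc $D_c=\sigma\cap X$.

Each has self-intersection $-1$ relative to a constant vector field on $T^2$ that is not tangent to its boundary. For the vanishing discs see [GS, §8.2]. The manifold $X$ is simply connected, because $E(1)$ is simply connected and the meridian of the removed fibre bounds $D_c$.

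### 2.2. Clasps

Let $K$ be a knot in a closed oriented 3-manifold $L$, with exterior $E$. Write $\partial E=S^1_\mu\times S^1_\lambda$, where the $\mu$-circles are meridians. Let $\Pi$ be a pair of pants with boundary circles $\partial_a,\partial_b,\partial_c$.

A *clasp* for $K$ is a proper immersion $j:\Pi\to E$ with two properties.

* It maps $\partial_a$ and $\partial_b$ diffeomorphically onto distinct meridians $\{\lambda=\lambda_a\}$ and $\{\lambda=\lambda_b\}$. It maps $\partial_c$ diffeomorphically onto a graph over $S^1_\lambda$.
* Its self-intersection set is a single arc $\gamma$ of transverse double points. The preimage of $\gamma$ consists of an arc $\gamma_a$ from $\partial_a$ to $\partial_c$ and an arc $\gamma_b$ from $\partial_c$ to $\partial_b$.

Every twist knot has a clasp: intersect its usual clasp disc with $E$.

Choose a smooth map $\vartheta:\Pi\to S^1$ with
$$\vartheta=0\text{ on }\partial_a\cup\gamma_a,\qquad \vartheta=\tfrac12\text{ on }\gamma_b,\qquad \vartheta=\mu+\text{const on }\partial_b.\tag{2}$$
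Such a map exists because $H^1(\Pi)\to H^1(\partial_a\sqcup\partial_b)$ is onto. Put $U=E\times S^1_\theta$. Since $\vartheta$ separates $\gamma_a$ from $\gamma_b$, the map $(j,\vartheta):\Pi\to U$ is an embedding. Call its image $\widetilde\Pi$ and its boundary curves $a,b,c$.

The curve $c$ is the graph of a map $\lambda\mapsto(\mu_c(\lambda),\theta_c(\lambda))$, with $\theta_c(\lambda_a)=\frac12$ and $\theta_c(\lambda_b)=0$. In the coordinates $\mu'=\mu-\mu_c$ and $\theta'=\theta-\theta_c$ on $\partial U$,
$$a=\{\lambda=\lambda_a,\ \theta'=\tfrac12\},\quad b=\{\lambda=\lambda_b,\ \theta'-\mu'=\tfrac12\},\quad c=\{\mu'=\theta'=0\}.$$

### 2.3. The manifolds $M$ and $W$

Identify $S^1_\lambda$ with $\{|s|=1\}$ so that $\lambda_a\mapsto1$ and $\lambda_b\mapsto-1$. Glue $U$ to $X$ over this identification by
$$(\phi_1,\phi_2)=\bigl(\pm(\theta'-\mu'),\ \theta'\bigr),\tag{3}$$
with either sign. Call the result $M$, oriented so as to extend the orientation of $X$. The curves $a,b,c$ are glued to the boundaries of $D_a,D_b,D_c$. Hence
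$$S=\widetilde\Pi\cup D_a\cup D_b\cup D_c$$
is an embedded sphere.

The field $\partial_\theta$ is nowhere tangent to $\widetilde\Pi$, and on $\partial X$ it is a constant field on $T^2$. Therefore $S\cdot S=-3$.

The sphere $S$ meets $F_\infty$ once, where $\sigma$ does. A regular neighbourhood $P$ of $S\cup F_\infty$ is thus the star-shaped plumbing with central weight $-2$ and legs
$$(-2),\qquad(-2,-2),\qquad(-2,-2,-2,-2,-2,-3).$$
The legs have continued fractions $2$, $3/2$ and $13/11$, and $-2+\frac12+\frac23+\frac{11}{13}=\frac1{78}$. So $\partial P=-Y$.

Define
$$W=M\setminus\operatorname{int}P.$$
Then $\partial W=Y$ and $\chi(W)=12-11=1$. A meridian of $S$ is the exceptional fibre $O\subset Y$ of order 13.

## 3. The fundamental group

**Proposition 1.** We have $\pi_1W\cong\pi_1L$. If this group is finite, $W$ is a rational homology ball. If it is trivial, $W$ is contractible.

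The main point is the following lemma.

**Lemma 2.** The meridian of $S$ is trivial in $G=\pi_1(M\setminus(S\cup F_\infty))\cong\pi_1W$.

*Proof.* **Step 1: framings.** View $\partial U$ as a bundle of tori over $S^1_\lambda$, and orient it. A parallel copy of $D_a$ shows that, in $G$, the push-off of $a$ within its fibre equals the $\varepsilon$-th power of its right-handed meridian, where $\varepsilon=\pm1$. The same holds for $b$, with the same $\varepsilon$.

Reversing the orientation of $\partial U$ changes the sign of $\varepsilon$. Choose the direction of $\lambda$ so that $\varepsilon=1$ for the orientation $(\mu,\lambda,\theta)$, and call this orientation positive.

**Step 2: relations from the clasp.** Take a thin box $[-1,1]^2_{u,v}\times[0,1]_r\subset E$ around $\gamma$. After a small isotopy along the $\theta$-circles, the two sheets of $\widetilde\Pi$ over the box are
$$\{v=0,\ \theta=0\}\quad\text{and}\quad\{u=0,\ \theta=\tfrac12\}.$$
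At $r=0$ they end on $a$ and $c$ respectively, and we take the fibres of $\partial U$ there to be $v=\text{const}$. At $r=1$ they end on $c$ and $b$, and we take the fibres to be $u=\text{const}$.

Replacing $u$ by $-u$ if necessary, assume that $(u,v,\theta)$ is positive at $r=0$. The two ends of the box inherit opposite boundary orientations, so $(v,u,\theta)$ is positive at $r=1$.

Use the base point $(u,v,\theta)=(0,0,\frac14)$, transported along the box. For signs $i,k$, let $g_{ik}$ be the loop that goes within the level $\theta=\frac14$ to the corner $(u,v)=(i1,k1)$, runs once around the $\theta$-circle, and returns. Its class in $G$ does not depend on $r$. Put
$$g=g_{--},\qquad\alpha=g^{-1}g_{-+},\qquad\beta=g_{+-}\,g^{-1}.$$

At $r=0$, orient $a$ by increasing $u$. The loop $\alpha$ encircles $a$ counterclockwise in the $(v,\theta)$-plane, so it is the right-handed meridian. Let $A$ be $a$ translated by $\frac14$ in $\theta$. Step 1 gives $A=\alpha$. In the fibre $v=-1$, punctured by $c$, we can slide $g_{+-}$ along $A$ to $g_{--}$. Thus $g_{+-}A=Ag$, that is,
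$$\beta g\alpha=\alpha g.\tag{4}$$

At $r=1$, orient $b$ by increasing $v$, and let $B$ be $b$ translated by $-\frac14$ in $\theta$. The loop $\beta$ is counterclockwise in the $(u,\theta)$-plane, so $B=\beta$. Sliding in the fibre $u=-1$ gives $g_{-+}B=Bg$, that is,
$$g\alpha\beta=\beta g.\tag{5}$$

Eliminate $\beta$ from (4) and (5), and then instead eliminate $\alpha$. This gives
$$gA^2g=AgA^{-1}gA,\qquad gB^2g=BgB^{-1}gB.\tag{6}$$
Here $(g,A)$ is a free basis for the fundamental group of the punctured fibre $v=-1$ at $r=0$. Likewise $(g,B)$ is a free basis for the punctured fibre $u=-1$ at $r=1$.

**Step 3: both relations on one fibre.** Now orient $a$ and $b$ by increasing $\mu$. By (2), the $\theta$-circle has class $[b]-[a]$ in the homology of a fibre.

Step 2 applies equally with $(u,v)$ replaced by $(-u,-v)$. For one of these two choices, $u$ and $v$ at $r=0$ decrease as $\mu$ and $\lambda$ increase. Then the first relation in (6) holds on a fibre just after $\lambda_a$, with $[A]=-[a]$. Similarly, for one of the two choices the second relation holds on a fibre just before $\lambda_b$, with $[B]=[b]$.

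So both relations hold on any punctured fibre $T^\circ$ over the interval from $\lambda_a$ to $\lambda_b$. Let $(e,f)$ be a free basis of $\pi_1T^\circ$ with classes $(-[a],[b])$.

By Nielsen's theorem $\operatorname{Out}(F_2)=GL_2(\mathbb Z)$, ordered bases of $F_2$ with the same homology classes are simultaneously conjugate. We may therefore substitute $(g,A)=(ef,e)$ in the first relation and $(g,B)=(fe,f)$ in the second. In $G$ we obtain
$$ef^2e=fe^3f,\qquad fe^2f=ef^3e.\tag{7}$$
It follows that $fe^2f=(ef^2e)e^{-1}fe=fe^3fe^{-1}fe$, so $f=efe^{-1}fe$. With $x=e$ and $y=f^{-1}$, this is
$$xyx=yxy.\tag{8}$$
The second relation in (7) becomes $xyx^{-2}yx=y^3$. By (8), $xyx^{-2}=y^{-2}xy$, so
$$xy^2x=y^5.\tag{9}$$

**Step 4: monodromy.** Let $H\subset G$ be the image of $\pi_1T^\circ$. Remove $\infty$, $[1,2]$ and $[-2,-1]$ from the base of $X$. Over what remains, the punctured fibres form a bundle disjoint from $S\cup F_\infty$. Hence the monodromy around $\infty$ induces an automorphism of $H$.

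On homology this monodromy is a product of two transvections of the same sign, along $a$ and $b$. It has trace 1, its cube is $-1$, and it or its inverse sends $[a]$ to $\pm[b]$. So some power of it, of trace $\pm1$, sends $[x]$ to $[y]$. That power sends $[y]$ to $-[x]\pm[y]$. By Nielsen's theorem, $H$ has an automorphism
$$x\mapsto y,\qquad y\mapsto x^{-1}y^{\pm1}$$
for one of the two signs. We show that $H=1$ in either case.

For the plus sign, (8) maps to $yx^{-1}y^2=x^{-1}y^2x^{-1}y$. Using $xyx^{-1}=y^{-1}xy$, this becomes $xy^2x=y^3$. With (9) we get $y^2=1$ and $x^2=y$. Since $x$ and $y$ are conjugate by (8), $x=y=1$.

For the minus sign, (8) and (9) show that $(yx)^3=(xy)^3=xy^2xy^2=y^7$, and this element is central. Modulo the centre, the order of $y$ divides 7, while the order of its image $(yx)^{-1}$ divides 3. So $y$ is central. Then (8) gives $x=y$, and (9) gives $y=1$.

The meridian of $S$ is the loop around the puncture of $T^\circ$, so it is trivial in $G$. ∎

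*Proof of Proposition 1.* The quotient of $\pi_1Y$ by the normal closure of $O$ is $\langle q_1,q_2\mid q_1^2,q_2^3,q_1q_2\rangle=1$. By Lemma 2, the map $\pi_1Y\to\pi_1W$ is therefore trivial. Since $P$ and $X$ are simply connected,
$$\pi_1W\cong\pi_1M\cong\pi_1E/\langle\!\langle\pi_1\partial E\rangle\!\rangle\cong\pi_1L.$$
The last isomorphism holds because the clasp shows that $K$ is null-homotopic in $L$.

If this group is finite, then $H_3(W)\cong H^1(W,Y)=0$, and $\chi(W)=1$ gives $b_2(W)=0$. If it is trivial, then $H_2(W)\cong H^2(W)$ is also torsion-free. So $W$ is acyclic and simply connected, hence contractible. ∎

## 4. Symplectic structures

### 4.1. Explicit fibred knots with clasps

Let $N$ be the quotient of $S^1_x\times\mathbb R_y\times S^1_t$ by the group generated by
$$\tau(x,y,t)=(x+t,\ y+1,\ t).$$
Choose a smooth nondecreasing function $h$ with $h(y+1)=h(y)+1$ and $h=0$ on $[-\frac14,\frac14]$. Then $|h|\le1$ on $[-1,1]$. The form
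$$\Omega=(dx-h(y)\,dt)\wedge dy$$
is closed and $\tau$-invariant, and $\Omega\wedge dt$ is a volume form.

The kernel of $\Omega$ is spanned by $\partial_t+h(y)\partial_x$. The return map of this field on the torus $\{t=0\}$ is a Dehn twist along $\{y=\frac12\}$.

Put $\rho=\frac18$ and $\mathbb D=\{x^2+y^2\le\rho^2\}$, and let $E_0=N\setminus\operatorname{int}(\mathbb D\times S^1_t)$. On its boundary take $\mu=t$, and let $\lambda$ parametrize $\partial\mathbb D$.

Choose a smooth $f:\mathbb R\to[-1,1]$ with $f(y)=\pm1$ for $\pm y\ge\rho/2$. On the pair of pants
$$\Pi=\bigl(S^1_x\times[-1+\rho,\,1-\rho]\bigr)\setminus\operatorname{int}\mathbb D,$$
represent $x$ by a number in $[0,1]$ and define
$$j(x,y)=\Bigl(x,\ y,\ \tfrac12+f(y)\bigl(x-\tfrac12\bigr)\Bigr),\qquad \vartheta(x,y)=\tfrac{1+f(y)}2\bigl(x-\tfrac12\bigr).$$
Both maps are smooth across $x=0$, because $f=\pm1$ near those points of $\Pi$. In $N$ we have
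$$\begin{aligned}
j(x,y)&=(x,y,x)\sim(0,y-1,x), & \vartheta&=x-\tfrac12 &&(y\ge\rho/2),\\
j(x,y)&=(x,y,-x)\sim(0,y+1,-x), & \vartheta&=0 &&(y\le-\rho/2).
\end{aligned}\tag{10}$$

By (10), $j$ maps into $E_0$. It sends $\partial_a=\{y=-1+\rho\}$ and $\partial_b=\{y=1-\rho\}$ to the meridians over $(0,\rho)$ and $(0,-\rho)$. It sends $\partial_c=\partial\mathbb D$ to a graph over $S^1_\lambda$.

A double point must come from points of $\Pi$ at heights $y$ and $y-1$, with $\rho\le y\le1-\rho$. By (10) the two sheets there are $\{x=t\}$ and $\{x=0\}$. They meet transversally in one arc. So $j$ is a clasp, with
$$\gamma_a=\{0\}\times[-1+\rho,-\rho],\qquad\gamma_b=\{0\}\times[\rho,1-\rho],$$
and $\vartheta$ satisfies (2).

On $\Pi$ we compute
$$j^*\Omega=(1-hf)\,dx\wedge dy\ \ge0.\tag{11}$$
The pullback of $dt\wedge d\theta$ under $(j,\vartheta)$ vanishes for $|y|\ge\rho/2$. On the rest of $\Pi$ we have $j^*\Omega=dx\wedge dy$.

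The annulus $\{t=0,\ |x-\frac12|\le\frac14\}$ lies in the interior of $E_0$. It misses $j(\Pi)$, since $t\circ j=0$ forces $x=0$. For an integer $p\neq0$, cut along this annulus and reglue by a $p$-fold Dehn twist
$$(x,y)\mapsto(x,y+p\,k(x)),$$
where $k$ increases from 0 to 1 in the interior of $[\frac14,\frac34]$. Call the result $E_p$.

The twist preserves $dx\wedge dy$. Gluing in flow-box coordinates for $\ker\Omega$, we find that $\Omega$ and $dt$ descend to $E_p$. The clasp and (11) are unchanged.

The manifold $E_p$ is the exterior of the binding of an open book whose page is a one-holed torus. Its monodromy is the product of one Dehn twist and a $p$-fold Dehn twist, along curves meeting once. This is a positive or negative stabilization of an annular open book. So the ambient manifold $L_p$ is a lens space with $\pi_1L_p=\mathbb Z/|p|$.

For $p=\pm1$ we have $L_p=S^3$, and the page is a plumbing of two Hopf bands. One sign gives a trefoil and the other gives the figure-eight knot.

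### 4.2. The symplectic form

Form $U$, $M$, $S$ and $W$ from $E_p$. Identify the base of $X$ with $\mathbb D$, preserving orientation. Choose the sign in (3) so that $dt\wedge d\theta$ is positive on the fibres of $\partial X$.

The formulas above remain valid if we shrink $\mathbb D$ slightly and lengthen $\Pi$ accordingly. Over the resulting overlap annulus, $\widetilde\Pi$ consists of a section and two cylinders over radial segments. We perform the gluing (3) over this whole annulus, matching these segments with real segments in the $s$-plane. Then $S$ is smooth, and $dt\wedge d\theta$ is defined near $\partial X$, where it vanishes on $D_a$ and $D_b$.

Extend $\Omega$ over $X$ as $\pi^*(dx\wedge dy)$.

Choose a Kähler form $\kappa$ on $E(1)$ with fibre area 1. By averaging, assume that both involutions (1) send $\kappa$ to $-\kappa$. Then $\kappa$ vanishes on $D_a$ and $D_b$.

**Lemma 3.** The form $dt\wedge d\theta$ on $U$ extends to a closed form $\zeta$ on $M$ that equals $\kappa$ near the singular fibres of $X$, is positive on the regular fibres, and vanishes on $D_a$ and $D_b$.

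*Proof.* Since $H^3(X,\partial X)\cong H_1(X)=0$, there is a closed extension $\zeta_1$.

Consider $D_a$, $D_b$ and the eight components of $F_\infty$ that form $E_8$. Their classes are linearly independent in $H_2(X,\partial X;\mathbb R)$. Indeed, the boundaries of the two discs are independent, and the $E_8$ form is nondegenerate. After adding a closed form supported in the interior of $X$, we may therefore assume that $\zeta_1$ and $\kappa$ have equal integrals on these ten surfaces. They also have equal integrals on a fibre, hence on every component of every fibre.

Cover the base by a thin collar $O_0$ and by small interior discs $O_i$, each containing at most one critical value. The group $H_2(\pi^{-1}O_i)$ is generated by fibre components, so $\kappa-\zeta_1=d\eta_i$ over $O_i$. Take a subordinate partition of unity $\{\chi_i\}$ that is constant near each critical value, and put
$$\zeta_2=\zeta_1+d\sum_{i\ge1}(\chi_i\circ\pi)\,\eta_i.$$
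On regular fibres this restricts to $\chi_0\zeta_1+(1-\chi_0)\kappa>0$. It equals $\kappa$ near the singular fibres and $\zeta_1$ near $\partial X$.

The restriction of $\zeta_2$ to $D_a$ has integral zero, and it vanishes near the centre and the boundary. So it equals $d\eta$, with $\eta$ compactly supported in the cylinder $\{1<s<2,\ \phi_2=\frac12\}$. Put $r=\operatorname{Re}s$. After subtracting a compactly supported exact form, we may write
$$\eta=F_1(r,\phi_1)\,dr+F_2(r)\,d\phi_1.$$
Extend $\eta$ by the same formula, multiplied by a narrow cutoff function of $\operatorname{Im}s$. The differential of this extension vanishes on all fibres. It is supported away from the singular fibres, $\partial X$ and $D_b$. Subtract it from $\zeta_2$, and then do the same for $D_b$. ∎

**Proposition 4.** For every $p\ne0$, the manifold $W$ constructed from $E_p$ is a Liouville domain.

*Proof.* Put $\omega=\Omega+\delta\zeta$ with $\delta>0$ small. Then
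$$\omega^2=2\delta\,\Omega\wedge\zeta+\delta^2\zeta^2.$$
Near the singular fibres, $\Omega\wedge\kappa\ge0$ and $\kappa^2>0$. Everywhere else, $\Omega\wedge\zeta>0$. So $\omega$ is symplectic for small $\delta$. It is positive on the components of $F_\infty$.

Orient $S$ by $dx\wedge dy$ on $\Pi$. This agrees with the complex orientation of $D_c$, since near $c$ the sphere is a graph over the $(x,y)$-plane. For small $\delta$, the form $\omega|_S$ is positive on $D_c$ and zero on $D_a\cup D_b$. It is nonnegative on $\widetilde\Pi$ by (11) and the two sentences following it.

Choose an area form $\nu$ on $S$ with the same integral as $\omega|_S$. Write $\nu-\omega|_S=d\eta$, and extend $\eta$ to $M$. For small $\epsilon>0$, the form $\omega+\epsilon\,d\eta$ is symplectic and positive on the components of $F_\infty$. On $S$ it restricts to $(1-\epsilon)\,\omega|_S+\epsilon\nu>0$.

Thus $S\cup F_\infty$ is a *symplectic divisor*: a connected union of closed symplectic surfaces with positive transverse intersections and no triple points. We use the following theorem of Li and Mak [LM, Theorem 1.3].

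> Suppose the intersection form of a symplectic divisor is not negative definite, and the symplectic form is exact on the boundary of its plumbing. Then, after a deformation of the ambient symplectic form, the divisor has a plumbing neighbourhood with strongly concave boundary.

The hypotheses hold, because $[F_\infty]^2=0$ and $Y$ is a homology sphere. Hence $W$ is a strong filling.

By Proposition 1, $H^2(W;\mathbb R)=0$. Also $H^1(Y;\mathbb R)=0$. So the Liouville form near $\partial W$ extends to a primitive of the symplectic form on all of $W$. ∎

Propositions 1 and 4 prove **Theorem B**.

## 5. Proof of Theorem A

For $n\ne0$, let $K_n\subset S^3$ be a twist knot with Alexander polynomial
$$\Delta_n(t)=nt-(2n-1)+nt^{-1}.$$
Let $W_n$ be the manifold $W$ obtained from a clasp for $K_n$. For the trefoil $K_1$ and the figure-eight knot $K_{-1}$, use the construction of Section 4. Put $W_0=W^-(2)$.

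By Proposition 1, every $W_n$ is contractible. They have the same boundary, so they are homeomorphic [Fr, Bo]. Proposition 4 gives part (3).

### 5.1. Closing up

Let $\widehat W_n$ be $W_n$ with a 0-framed 2-handle attached along $O$. For $n\ne0$,
$$\widehat W_n=U\cup\pi^{-1}\{1\le|s|\le3\}.\tag{12}$$
Indeed, $S$ meets the right side in a disc whose exterior is $W_n$ and whose meridian is $O$. The framing is 0 because the new boundary is a torus bundle, so has positive first Betti number. This torus bundle is the boundary of a cusp neighbourhood and has $b_1=1$.

For $n=0$, Mark and Tosun [MT, Lemma 3.3] showed that $\widehat W_0$ is the cusp neighbourhood itself.

Let $C$ be the complement of a cusp neighbourhood in the K3 surface $E(2)$. It is a genus one Lefschetz fibration over a disc, with 22 nodal fibres.

**Lemma 5.** For $n\ne0$ and any orientation-compatible gluing, $\widehat W_n\cup C$ is a Fintushel–Stern knot surgery $E(2)_{K_n}$ along a fibre.

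*Proof.* A torus bundle with $b_1=1$ has a unique torus fibration up to isotopy. So we may assume that the gluing preserves fibres.

By (12), the complement of $U$ is then a genus one Lefschetz fibration over a disc, with 24 nodal fibres and trivial boundary monodromy. By the classification of such fibrations [GS, Chapter 8], it is the exterior of a fibre in $E(2)$.

It is glued to $U$ by a map sending the $(\mu,\theta)$-tori to fibres. This differs from a knot surgery gluing by a fibre- and orientation-preserving diffeomorphism of the boundary. Such a diffeomorphism extends over the fibre exterior [GS, §8.3]. ∎

By [FS2], the Seiberg–Witten polynomial of $E(2)_{K_n}$ is $\Delta_n(e^{2[F]})$, where $F$ is the fibre. The invariants therefore have absolute values
$$|2n-1|\text{ on the class }0,\qquad |n|\text{ on the classes }\pm2[F],\tag{13}$$
and they vanish on all other classes. Formula (13) also holds for $n=0$, for the manifold $\widehat W_0\cup C=E(2)$.

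### 5.2. The manifolds are distinct

Suppose that $W_m\cong W_n$ with $n\ne0$. The diffeomorphism preserves orientation, because $Y$ has no orientation-reversing diffeomorphism.

Every diffeomorphism of $Y$ is isotopic to one preserving the Seifert fibration [BO], and hence preserving $O$. So $\widehat W_m\cong\widehat W_n$. Lemma 5 and (13) now give $|m|=|n|$ and $|2m-1|=|2n-1|$. Hence $m=n$. This completes part (1).

### 5.3. The obstruction

The case $n=0$ of part (2) is [Ca, Theorem 1.1]. Let $|n|\ge2$, and suppose that $(W_n\#Z,\omega)$ is a weak filling of a contact structure $\xi$ on $Y$.

Then $\xi$ is tight. All tight contact structures on $Y$ are contactomorphic [MT, Theorem 1.7]. The Milnor fillable one is supported by the Milnor open book of the coordinate $z_3$ on $\{z_1^2+z_2^3+z_3^{13}=0\}$ [CNP]. This open book has genus one and binding $O$. So $\xi$ is supported by a genus one open book with binding isotopic to $O$.

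Eliashberg [El, Theorem 1.1] showed that the form on a weak filling extends over a page-framed 2-handle attached along the binding, and is positive on the fibres of the new boundary. We obtain such a form on $\widehat W_n\#Z$.

Glue on $C$, matching the fibrations. The group $H^2(\partial C;\mathbb R)\cong\mathbb R$ is detected by the fibre, which is nonzero in $H_2(C;\mathbb R)$. So $\omega$ extends over $C$ as a closed form.

All fibres of $C$ are irreducible. The partition of unity argument in Lemma 3, in its version for Lefschetz fibrations [GS, §10.2], makes the extension positive on the fibres and Kähler near the critical points. It does not change the form near $\partial C$. Now add the pullback of a nonnegative 2-form on the base that vanishes near the boundary and is large outside a thin collar. The result is symplectic. By Lemma 5, $E(2)_{K_n}\#Z$ is a closed symplectic manifold.

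Since $b^+(E(2)_{K_n})=3$, the theorem of Kotschick, Morgan and Taubes [KMT] shows that $b^+(Z)=0$ and that $\pi_1Z$ has no nontrivial finite quotient. In particular, $H_1(Z)=0$.

For such $Z$, the generalized blow-up formula [KMT, Frø] says that each nonzero Seiberg–Witten invariant of $E(2)_{K_n}\#Z$ equals, up to sign, an invariant of $E(2)_{K_n}$. By Taubes [Ta], the canonical class has invariant $\pm1$. But for $|n|\ge2$, neither number in (13) equals 1. This contradiction proves part (2). ∎

## 6. Proof of Theorem C

Fintushel and Stern [FS1] showed that $\Sigma(2,3,7)$ bounds a smooth rational homology ball. We construct a Liouville one from a free quotient of a domain of Geiges [Ge] and Mitsumatsu [Mi].

Let $\varphi=(1+\sqrt5)/2$ and $A=\operatorname{diag}(\varphi,-\varphi^{-1})$. Since $A^2=A+1$, the map $A$ is an automorphism of the lattice $\Gamma$ spanned by $(1,1)$ and $A(1,1)$. Put $T=\mathbb R^2/\Gamma$. The cotangent lift
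$$\widetilde A(x,p_1,p_2)=(Ax,\ \varphi^{-1}p_1,\ -\varphi p_2)$$
preserves the Liouville form $p_1dx_1+p_2dx_2$ on $T^*T$ and changes the sign of $p_1p_2$. Define
$$V=\{p_1>0,\ |p_1p_2|\le1\}/\langle\widetilde A\rangle.$$
The action is free and the quotient is compact. The Liouville field $p_1\partial_{p_1}+p_2\partial_{p_2}$ increases $|p_1p_2|$ along the boundary. So $V$ is a Liouville domain.

The domain $V$ deformation retracts onto the mapping torus of $A$. Since $A-1$ is invertible and $\det A=-1$, it has the rational homology of a circle.

The boundary $\partial V=\{p_1>0,\ p_1p_2=1\}/\langle\widetilde A^2\rangle$ is the torus bundle with monodromy $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$. This is 0-surgery on the figure-eight knot. The dual knot $\ell=\{x=0\}$ is Legendrian, and its contact framing is given by the direction $\partial_{x_1}$.

In the coordinates $(x,p_1)$ on $\partial V$, the map $(x,p_1)\mapsto(Ax,\varphi^{-1}p_1)$ reverses orientation and preserves $\ell$ with this framing. An orientation-reversing diffeomorphism of the figure-eight exterior fixes only two slopes, the meridian and the longitude. The longitude is the meridian of $\ell$. So the contact framing of $\ell$ is the meridian of the figure-eight knot.

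Thus $\ell$, with its contact framing, is a 0-framed meridian in the surgery diagram. Attach a Weinstein 2-handle along $\ell$. Its framing is $-1$. Blowing down this meridian shows that the new boundary is $+1$-surgery on the figure-eight knot, which is $\Sigma(2,3,7)$.

The curve $\ell$ represents twice a generator of $H_1(V)\cong\mathbb Z$. So the resulting Liouville domain is a rational homology ball. ∎
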